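\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cL}{\mathcal{L}}

\title{Approximability of Distance-Constrained Vehicle Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the classical distance-constrained vehicle routing problem (DVRP). The input is a metric with integer distances on a depot and $n$ clients, together with a bound $D$. The clients have to be covered by as few routes as possible, each starting at the depot and having length at most $D$. Nagarajan-Ravi [Networks 2012] gave an $O(\log D)$-approximation, and Friggstad-Swamy [STOC 2014] improved the ratio to $O(\log D/\log\log D)$. Whether a constant ratio is possible has been the main open question about this problem. We show that it is not possible unless $\mathrm{P}=\mathrm{NP}$. More precisely, for every large fixed $D$ it is NP-hard to approximate DVRP within $(\log\log D)^{1/2-o(1)}$. When $D$ is unrestricted we obtain hardness $(\log n)^{1/2-o(1)}$, unless NP has randomized quasi-polynomial time algorithms. We also give a polynomial time $O((\log\log D)^2)$-approximation. So the best achievable ratio in terms of $D$ is $(\log\log D)^{\Theta(1)}$. The algorithm cuts time windows at the boundaries of a hierarchical decomposition, and the reduction shows that choosing the level at which to cut is hard.
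\end{abstract}

\section{Introduction}
Vehicle routing has long been a central topic in Operations Research and in approximation algorithms. One of its most basic questions is how many vehicles are needed when each has a limited range. In the \emph{distance-constrained vehicle routing problem} (DVRP) we are given a depot $r$, a set of $n$ clients, a metric $c$ on these points, and a bound $D$. We have to visit all the clients using the minimum number of routes, each of which starts at $r$ and has length at most $D$. The variant in which vehicles must return to the depot is equivalent up to a factor of $2$.

The problem has been studied since the 1980s \cite{LDN84,LSD92}. It contains the decision version of TSP, and on star metrics it contains bin packing. It is also the simplest case of minimizing a fleet subject to time windows: all clients are released at time $0$ and share the deadline $D$. Several closely related problems have constant factor approximations, but the existence of one for DVRP has remained open \cite{NR12,FS14}. In this paper we answer this question in the negative.

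\subsection{Related Works}
Maximizing the number of clients on a single route is the orienteering problem, which has constant factor approximations \cite{BCKLMM07,BBCM04}. Combined with the greedy algorithm for set cover, these give an $O(\log n)$-approximation for DVRP. Nagarajan and Ravi \cite{NR12} showed how to find $O(\log\frac1\eps)$ times the optimum number of routes if the bound may be exceeded by a factor $1+\eps$. For integer distances this implies an $O(\log D)$-approximation. They also gave a $2$-approximation on trees, and the tree case was studied further by Dufay et al. \cite{DMZ23}. If the routes may start anywhere, a constant ratio is known for all metrics \cite{AHL06}.

The closest work to ours is by Friggstad and Swamy \cite{FS14}. They gave a constant factor approximation for regret-bounded vehicle routing, in which every client must be reached at most $R$ time units later than along a shortest path. From this they derived an $O(\min\{\opt,\log D/\log\log D\})$-approximation for DVRP. To the best of our knowledge these are still the best upper bounds for general metrics, and no super-constant lower bound was known. Deciding whether one vehicle suffices is NP-hard, which rules out ratios below $2$.

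Our algorithm has some resemblance to the work of Hyatt-Denesik, Rahgoshay and Salavatipour \cite{HRS20} on throughput maximization. They partition the time line into nested intervals and attach each job to the level that matches the length of its window. Then they cut off the ``head'' and ``tail'' of the windows of loose jobs, so that these windows end at boundaries of their level. This leads to sub-problems with few distinct release times and deadlines, and to a PTAS for a constant number of machines and processing times. See \cite{AGTW26} for later work on throughput maximization, and \cite{RS24} for hierarchical decompositions in single-vehicle routing with deadlines.

Our reduction passes through vertex cover in hypergraphs. Near-optimal hardness is known for uniform hypergraphs \cite{DGKR05} and for partite ones \cite{GSS15}. Saket and Sviridenko \cite{SS12} proved hardness $\Omega(\log\Delta/(\log\log\Delta)^2)$ for degree $\Delta$ and edges of size $\Theta(\log\Delta)$. Our Lemma \ref{lem:hyper} is a partite variant with the same trade-off between gap and degree. We claim no novelty for it, and prove it only because we need its exact form. We also use random sparsification in the style of Trevisan \cite{T01}, and the cylinder intersections of Babai, Nisan and Szegedy \cite{BNS92}. The picture of geometrically growing supplies of ever weaker resources appears in work on fire containment and non-uniform $k$-center \cite{CC10,CGK16}.

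\subsection{Our Results}
Throughout the paper distances are integers. Our main theorem rules out every constant ratio.

\begin{theorem}\label{theo:hard}
There is a constant $c_0>0$ for which the following hold.
\begin{enumerate}
\item[(a)] For every sufficiently large fixed $D$, it is NP-hard to approximate DVRP with bound $D$ within $c_0\sqrt{\log\log D}/(\log\log\log D)^{3/2}$. In particular, DVRP has no constant factor approximation unless $\mathrm{P}=\mathrm{NP}$.
\item[(b)] Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{\mathrm{polylog}\,n})$, no quasi-polynomial time algorithm approximates DVRP within $c_0\sqrt{\log n}/(\log\log n)^{3/2}$.
\end{enumerate}
\end{theorem}

These lower bounds carry over to the more general problems in which clients have individual deadlines or time windows. Our second theorem shows that a doubly logarithmic dependence on $D$ is the right one.

\begin{theorem}\label{theo:alg}
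DVRP has a deterministic polynomial time $O((\log\log D)^2)$-approximation algorithm.
\end{theorem}

For example, if $D$ is polynomial in $n$, the ratio improves from $O(\log n/\log\log n)$ to $O((\log\log n)^2)$. We also improve the bicriteria bound of \cite{NR12} exponentially.

\begin{corollary}\label{cor:bi}
For every small $\eps>0$ one can find in polynomial time $O((\log\log\frac1\eps)^2)\cdot\opt$ routes of length at most $(1+\eps)D$ that cover all the clients. Unless $\mathrm{P}=\mathrm{NP}$, the factor must be at least $(\log\log\frac1\eps)^{1/2-o(1)}$.
\end{corollary}

We do not determine the exact exponent of $\log\log D$, which lies between $1/2$ and $2$.

Our algorithm resembles the scheme of \cite{HRS20}, but works on a different axis. The window of a client $v$ is $[c(r,v),D]$, and we call its length the slack of $v$. We build the hierarchy on the \emph{logarithm of the slack}. A route serving $v$ defines a span on this axis, from the smallest slack on the route to the slack of $v$. We attach this span to a level and cut the tail of the window of $v$ at a boundary of that level. Clients that are cut at the same boundary have windows of equal length, and so form a regret-bounded instance. There are only $O(\log\log D)$ levels, which gives Theorem \ref{theo:alg}. The random offset and the dynamic program of \cite{HRS20} are not needed. For Theorem \ref{theo:hard} we construct instances in which each client can be served at any level, and in which choosing the levels is a vertex cover problem.

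\section{Preliminaries}
We assume that distinct points have positive distance and that $c(r,v)\le D$ for every client $v$. A \emph{route} is a path starting at $r$. It is \emph{feasible} if its length is at most $D$, and $\opt$ is the minimum number of feasible routes that cover the clients. A feasible route closes to a tour of length at most $2D$. Conversely, a tour of length at most $2D+1$ splits into two feasible routes: take the longest feasible prefix, and traverse the remaining clients backwards from the depot. So our theorems also hold for closed tours.

The \emph{slack} of $v$ is $\sigma(v)=D-c(r,v)$. The \emph{regret} of a route ending at $w$ is its length minus $c(r,w)$. Equivalently, it is the sum of $\hat c(x,y)=c(r,x)+c(x,y)-c(r,y)$ over the steps $(x,y)$ of the route. The function $\hat c$ is non-negative, satisfies the triangle inequality, and has $\hat c(r,y)=0$. Hence skipping clients never increases the regret.

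We use three known results. A \emph{label cover} instance is a bipartite graph with sides $A$ and $B$, an alphabet $\Sigma$, and a map $\pi_{xy}:\Sigma\to\Sigma$ for each edge $xy$ with $x\in A$. A labeling of the vertices satisfies $xy$ if $\pi_{xy}$ maps the label of $x$ to the label of $y$.

\begin{theorem}[\cite{ALMSS98,R98}, see \cite{F98}]\label{theo:lc}
For $0<\gamma\le 1/2$, a 3SAT formula of size $N$ can be mapped in time $N^{O(\log(1/\gamma))}$ to a label cover instance on a regular graph, whose degree and alphabet size are $(1/\gamma)^{O(1)}$. If the formula is satisfiable, some labeling satisfies all the edges. Otherwise no labeling satisfies more than a $\gamma$ fraction of them.
\end{theorem}

The usual statement has degree $d_A$ on one side and $d_B$ on the other. To make the graph regular, replace each vertex by as many copies as its degree and join all copies of adjacent vertices. Keeping one random copy of each vertex shows that this does not increase the value.

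\begin{theorem}[\cite{BBCM04}]\label{theo:orient}
Given a metric with polynomially bounded non-negative integer weights on its points, two end points, and a budget, there is a polynomial time $3$-approximation for the maximum weight path between the end points with length within the budget.
\end{theorem}

\begin{theorem}[\cite{FS14}]\label{theo:regret}
Let $U$ be a non-empty set of clients and let $R\ge0$. Suppose that the routes on $U$ of regret at most $R$ can be given non-negative values of total $k$, so that the routes through each client have total value at least $1$. Then one can find in polynomial time $O(k)$ routes on $U$ of regret at most $R$ that cover $U$.
\end{theorem}

{\bf Outline:} Section \ref{sec:hard} proves Theorem \ref{theo:hard}, except for one lemma about hypergraphs that is postponed to Section \ref{sec:hyper}. Section \ref{sec:alg} proves Theorem \ref{theo:alg} and Corollary \ref{cor:bi}, and can be read independently.

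\section{Proof of Theorem \ref{theo:hard}}\label{sec:hard}

\subsection{Overview of the Reduction}
We place the clients in \emph{zones} whose slacks decrease geometrically as we move away from the depot. Each zone holds a copy of the same covering instance. Moving between two clients of a zone costs their difference in slack plus a \emph{toll}, and the total toll of a route cannot exceed the smallest slack on it. So a route that ends soon after a zone can afford expensive links there, while a route that goes much farther can afford only cheap ones.

We group the possible numbers of zones between the current zone and the end of the route into $T$ levels, where level $t$ contains $s^{t-1}$ of these numbers. Level $t$ corresponds to part $t$ of a $T$-partite hypergraph. Clients correspond to edges, and a route of level $t$ follows edges that share a vertex of part $t$. If a small vertex cover exists, then a few routes ending in each zone are enough.

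The difficulty is that a route of level $t$ can also afford the links of all later levels, and could use them to jump from one vertex to another. To control this, we spread the clients of a zone over an $s$-ary hierarchy of time intervals, so that such a jump takes as long as crossing an interval of length $s^t$. In effect, a route of level $t$ then picks only $O(1)$ vertices per interval of this length. A random coloring of the time points ensures that changing the picks from one interval to the next does not help.

\subsection{Structure of the Covering Instances}
A hypergraph $H$ is \emph{$T$-partite} if its vertices are partitioned into $V_1,\dots,V_T$ and every edge has exactly one vertex in each part. We write $E$ for its set of edges and $\tau(H)$ for the minimum size of a vertex cover.

\begin{lemma}\label{lem:hyper}
For a prime $q$, a 3SAT formula of size $N$ can be mapped in time $N^{O(\log q)}2^{O(q\log^2q)}$ to an integer $\kappa\ge1$ and a $T$-partite hypergraph $H$ of degree at most $\Delta$, where $2\le T=O(q\log q)$ and $\log\Delta=O(q\log^2q)$, such that:
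\begin{itemize}
\item if the formula is satisfiable, $H$ has a vertex cover with at most $\kappa$ vertices in each part;
\item otherwise $\tau(H)\ge qT\kappa/64$.
\end{itemize}
\end{lemma}

We prove this in Section \ref{sec:hyper}. Fix such a hypergraph and set
\[ \chi=T\Delta,\qquad s=8T^2\Delta^2,\qquad Z=s^T. \]
Every edge meets fewer than $\chi$ other edges. So we can greedily color the edges with $\chi$ colors in such a way that edges of the same color are disjoint.

A \emph{position} is an integer $z\in\{0,\dots,Z-1\}$. Write $z=\sum_{t=1}^Tz_ts^{t-1}$ in base $s$, and let $z_{-t}$ be the tuple of all digits other than $z_t$. This tuple carries the same information as the pair $(\lfloor z/s^t\rfloor,\ z\bmod s^{t-1})$.

\begin{definition}
A \emph{cylinder intersection} is a set of the form $\{z: z_{-t}\in Y_t\text{ for all }t\}$, where $Y_1,\dots,Y_T$ are sets of tuples. A coloring of the positions with $\chi$ colors is \emph{good} if every cylinder intersection of size at least $Z/(4\Delta)$ contains all the colors.
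\end{definition}

\begin{lemma}\label{lem:color}
A uniformly random coloring is good with probability at least $1/2$.
\end{lemma}
\begin{proof}
There are at most $2^{Ts^{T-1}}$ cylinder intersections. A fixed set of at least $Z/(4\Delta)$ positions misses a fixed color with probability at most $\exp(-Z/(4\Delta\chi))=\exp(-2Ts^{T-1})$. So the failure probability is at most $\chi\exp(-Ts^{T-1})\le se^{-2s}\le1/2$.
\end{proof}

Fix a coloring of the positions. An \emph{item} is a pair $(z,e)$ consisting of a position and an edge of the same color. A \emph{$t$-line} is a pair $(v,y)$, where $v\in V_t$ and $y$ is a tuple of $T-1$ digits. It \emph{contains} the items $(z,e)$ with $v\in e$ and $z_{-t}=y$. Every item lies on exactly one $t$-line for each $t$. A \emph{line} is a $t$-line for some $t$.

\begin{lemma}\label{lem:lift}
If the coloring is good, then any set of lines that together contain all the items has size at least $\tau(H)s^{T-1}/4$.
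\end{lemma}
\begin{proof}
Let $\tau=\tau(H)$ and let $\cL$ be a set of fewer than $\tau s^{T-1}/4$ lines. For a position $z$ define
\[ S(z)=\bigcup_{t=1}^T\{v\in V_t:(v,z_{-t})\in\cL\}. \]
Each line contributes to exactly $s$ of these sets, so $\sum_z|S(z)|<\tau Z/4$. Hence at least half of the positions have $|S(z)|\le\tau/2$. For such a position, at least $\tau/2$ edges are disjoint from $S(z)$. Otherwise, adding one vertex of each such edge to $S(z)$ would give a cover of size less than $\tau$.

Since $\tau\ge|E|/\Delta$, there are at least $Z|E|/(4\Delta)$ pairs $(z,e)$ with $e\cap S(z)=\emptyset$. So for some edge $e=\{v_1,\dots,v_T\}$, with $v_t\in V_t$, the set
\[ \{z:(v_t,z_{-t})\notin\cL\text{ for all }t\} \]
has size at least $Z/(4\Delta)$. This set is a cylinder intersection, so it contains a position $z$ with the same color as $e$. The item $(z,e)$ lies on no line of $\cL$.
\end{proof}

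\subsection{The Routing Instance}
Let $m_0=0$, let $m_t=m_{t-1}+s^{t-1}$ for $1\le t\le T$, and let $m=m_T$. For $0\le d<m$, the \emph{level} $t(d)$ is the index $t$ with $m_{t-1}\le d<m_t$. Thus exactly $s^{t-1}$ values of $d$ have level $t$. Set $\beta=4Zm$ and let $D$ be any integer with $D\ge\beta^{2m}$.

There are $m$ zones, numbered $j=m,\dots,2m-1$. Zone $j$ has a client $(j,z,e)$ for each item $(z,e)$. Put $u_j=m\beta^j$ and define
\[ \sigma(j,z,e)=(2Z-z)u_j,\qquad \sigma(r)=D. \]
Every client $x$ of zone $j$ satisfies
\begin{equation}\label{eq:range}
Zu_j<\sigma(x)\le 2Zu_j=\beta^{j+1}/2.
\end{equation}

We build a multigraph $G$ on the depot and the clients, and call its edges \emph{links}. Each link $xy$ has a toll, and its length is $|\sigma(x)-\sigma(y)|$ plus the toll. There are two kinds of links.
\begin{itemize}
\item A \emph{free link}, of toll $0$, joins the depot to each client, and joins any two clients in different zones.
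\item For each zone $j$ and each $t$, a \emph{$t$-link} of toll $\beta^{j-m_t+1}$ joins two distinct clients $(j,z,e)$ and $(j,z',e')$ whenever $e$ and $e'$ have the same vertex in $V_t$ and $z\equiv z'\pmod{s^{t-1}}$.
\end{itemize}
All lengths are integers, because $j\ge m\ge m_t$. Let $c$ be the shortest path metric of $G$. A walk from $r$ to $x$ has length at least $D-\sigma(x)$, and the free link attains this. So $\sigma(x)$ is indeed the slack of $x$.

\begin{lemma}\label{lem:long}
A $t$-link in zone $j$ joins clients with different positions and has length at least $s^{t-1}u_j$. A free link with an end point in zone $j$ has length at least $Zu_j/2$.
\end{lemma}
\begin{proof}
If the ends of a $t$-link had the same position, their edges would intersect and have the same color, so they would be the same client. Hence $z-z'$ is a non-zero multiple of $s^{t-1}$, which gives the first claim.

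For the second claim we use (\ref{eq:range}) and $\beta\ge4$. A client in a lower zone has slack at most $2Zu_j/\beta\le Zu_j/2$. A client in a higher zone has slack at least $4Zu_j$, and so does the depot.
\end{proof}

\begin{lemma}\label{lem:yes}
If $H$ has a vertex cover $S$ with at most $\kappa$ vertices in each part, then $\opt<2m\kappa$. This holds for every coloring of the positions.
\end{lemma}
\begin{proof}
Number the vertices of $S$ in each part starting from $1$. We define a walk $W_{i,a}$ for every $1\le i\le2m-1$ and $1\le a\le\kappa$. It starts at the depot and goes through the zones $j$ with $0\le j-i<m$, in decreasing order of $j$.

In zone $j$, let $d=j-i$ and $t=t(d)$, and let $v$ be the $a$-th vertex of $S\cap V_t$. If there is no such vertex, the walk skips the zone. Otherwise it visits all the clients $(j,z,e)$ with
\[ v\in e\qquad\text{and}\qquad z\equiv d-m_{t-1}\pmod{s^{t-1}}, \]
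in increasing order of $z$. Any two of these clients are joined by a $t$-link, and they have different positions. The walk uses $t$-links inside the zone and free links between zones.

Each $t$-link used has toll $\beta^{i+d-m_t+1}\le\beta^i$, because $d<m_t$. There are at most $m$ zones and fewer than $Z$ such links in each, so the total toll is less than $Zm\beta^i$. Suppose the walk is non-empty and let $x$ be its last client. This client lies in a zone $j\ge i$, so $\sigma(x)>Zm\beta^i$ by (\ref{eq:range}). The slack decreases along the walk. Therefore its length is $D-\sigma(x)$ plus the total toll, which is less than $D$.

Finally, consider any client $(j,z,e)$. Some $v\in e$ is the $a$-th vertex of $S\cap V_t$, for some $a$ and $t$. Let $d=m_{t-1}+(z\bmod s^{t-1})$. Then $t(d)=t$ and $1\le j-d\le 2m-1$, and $W_{j-d,a}$ visits the client.
\end{proof}

\subsection{Structure of a Feasible Route}
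The next lemma is the heart of the reduction. It says that no route can do much more than the walks constructed above.

\begin{lemma}\label{lem:route}
Let $W$ be a walk in $G$ that starts at $r$ and has length at most $D$. Let $i$ be the lowest zone it visits, let $j\ge i$ be a zone, and let $t=t(j-i)$. Then the items of the clients that $W$ visits in zone $j$ lie on at most $12s^{T-t}$ $t$-lines.
\end{lemma}
\begin{proof}
Consider any visit of $W$ to a client $x$. The part of $W$ before this visit has length at least $D-\sigma(x)$ plus the tolls paid so far. Hence
\begin{equation}\label{eq:budget}
(\text{tolls paid before the visit})+(\text{length after the visit})\le\sigma(x).
\end{equation}
In particular, the total toll of $W$ is at most $\sigma(x)$. Taking $x$ in zone $i$ and using (\ref{eq:range}), the total toll is less than $\beta^{i+1}$.

For $t'<t$ we have $m_{t'}\le m_{t-1}\le j-i$. So a $t'$-link of zone $j$ has toll at least $\beta^{i+1}$, and $W$ does not use it.

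We may assume that $W$ visits zone $j$. By (\ref{eq:budget}) and (\ref{eq:range}), the part of $W$ after its first visit to this zone has length at most $2Zu_j$. Divide the visits to zone $j$ into \emph{runs}, which are maximal sub-walks that use only $t$-links of zone $j$. A run may consist of a single client. Every run after the first is entered by a free link or by a $t'$-link with $t'>t$. By Lemma \ref{lem:long}, this link has length at least $s^tu_j/2$. So there are at most $1+4s^{T-t}$ runs.

Along a run, the vertex in $V_t$ and the residue $z\bmod s^{t-1}$ do not change. The $t$-line of the current item is therefore determined by $\lfloor z/s^t\rfloor$. The positions on a run of length $\ell$ differ by at most $\ell/u_j$, so the run meets at most $\ell/(s^tu_j)+2$ $t$-lines. The runs have total length at most $2Zu_j$. Summing over them gives at most
\[ 2s^{T-t}+2(1+4s^{T-t})\le12s^{T-t} \]
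$t$-lines.
\end{proof}

\begin{lemma}\label{lem:no}
If the coloring is good, then $\opt\ge m\,\tau(H)/(48T)$.
\end{lemma}
\begin{proof}
Expand each route of an optimum solution to a walk in $G$ of the same length. For each walk and each zone it visits, take the lines given by Lemma \ref{lem:route}. For a fixed walk, different zones have different values of $d=j-i\in\{0,\dots,m-1\}$. So over all zones one walk contributes at most
\[ \sum_{d=0}^{m-1}12s^{T-t(d)}=12\sum_{t=1}^Ts^{t-1}s^{T-t}=12Ts^{T-1} \]
lines. In each zone, the lines taken contain all the items, so by Lemma \ref{lem:lift} there are at least $\tau(H)s^{T-1}/4$ of them. Hence $12Ts^{T-1}\cdot\opt\ge m\,\tau(H)s^{T-1}/4$.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem \ref{theo:hard}]
Apply the construction to the hypergraph of Lemma \ref{lem:hyper}. If the formula is satisfiable, then $\opt<2m\kappa$ by Lemma \ref{lem:yes}. If it is unsatisfiable and the coloring is good, then $\opt\ge qm\kappa/3072$ by Lemma \ref{lem:no}. So an algorithm with ratio $q/6144$ distinguishes the two cases.

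We have $\log Z=T\log s=O(q^2\log^3q)$ and $m\le Z$. Thus there is an absolute constant $C$ with
\[ \log\log\beta^{2m}\le Cq^2\log^3q. \]
There are at most $mZ|E|\le N^{O(\log q)}2^{O(q^2\log^3q)}$ clients.

For (a), given $D$, let $q$ be the largest prime with $Cq^2\log^3q\le\log\log D$. Then $D\ge\beta^{2m}$, and Bertrand's postulate gives $q=\Omega(\sqrt{\log\log D}/(\log\log\log D)^{3/2})$. Since $D$ is fixed, $T$, $\Delta$ and $s$ are bounded by constants. A good coloring exists by Lemma \ref{lem:color}, and we find one by exhaustive search. The reduction is deterministic and takes polynomial time.

For (b), let $q$ be a prime with $q=\Theta(\log N)$, let $D=\beta^{2m}$, and choose the coloring at random. Both $n$ and the bit length of the distances are at most $2^{O(q^2\log^3q)}$. So the reduction takes time $N^{\mathrm{polylog}\,N}$, and $q=\Omega(\sqrt{\log n}/(\log\log n)^{3/2})$. An algorithm with ratio $q/6144$ always returns fewer than $qm\kappa/3072$ routes if the formula is satisfiable. Otherwise it returns at least this many with probability at least $1/2$. If the algorithm runs in quasi-polynomial time, then repeating this test decides 3SAT in randomized quasi-polynomial time.
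\end{proof}

\section{Partite hypergraphs: Proof of Lemma \ref{lem:hyper}}\label{sec:hyper}
Apply Theorem \ref{theo:lc} with $\gamma=1/(129q^2)$. We may assume $|\Sigma|\ge2$. Identify $\Sigma$ with a subset of $\mathbb{F}_q^{\ell}$, where $\ell=\lceil\log_q|\Sigma|\rceil$. Let $\Phi$ be the set of affine maps $\mathbb{F}_q^{\ell}\to\mathbb{F}_q$, so $|\Phi|=q^{\ell+1}=q^{O(1)}$. For a uniformly random $f\in\Phi$, the values $f(a)$ for $a\in\Sigma$ are uniform and pairwise independent.

Let $k=\lceil2q\ln|\Sigma|\rceil$ and $T=4k$. For $1\le t\le T$, let $V_t=(A\cup B)\times\Phi\times\{t\}$. We call $\{x\}\times\Phi\times\{t\}$ a \emph{cloud} of $x$. For each edge $xy$ of the label cover instance, we add as an edge of $H$ every set $e$ with the following two properties.
\begin{enumerate}
\item[(i)] The set $e$ has at most one vertex in each part, and all its vertices lie in clouds of $x$ or $y$.
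\item[(ii)] For every $a\in\Sigma$, the set $e$ contains a vertex $(x,f,t)$ with $f(a)=0$ or a vertex $(y,f,t)$ with $f(\pi_{xy}(a))=0$.
\end{enumerate}
We then pad each edge with a new private vertex in every part that it misses. Each edge $xy$ gives at most $(2|\Phi|+1)^T$ sets. So $H$ has degree at most $\Delta=q^{O(1)}(2|\Phi|+1)^T$, and the bounds on $T$, $\Delta$ and the running time follow. Let $\kappa=|A\cup B|\,|\Phi|/q$.

Suppose that a labeling $\lambda$ satisfies all the edges. The set $\{(x,f,t):f(\lambda(x))=0\}$ has $\kappa$ vertices in each part. It is a vertex cover, by (ii) with $a=\lambda(x)$.

For the other direction, suppose $S$ is a vertex cover with
\[ |S|<qT\kappa/64=T|A\cup B|\,|\Phi|/64. \]
A private vertex can be replaced by a non-private vertex of its edge, so we may assume that $S$ has no private vertices. Call $x\in A\cup B$ \emph{sparse} if $S$ has at most $T|\Phi|/16$ vertices in the clouds of $x$. Fewer than a quarter of the vertices of $A\cup B$ fail to be sparse. Since the graph is regular, at least half of its edges have two sparse end points.

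\begin{lemma}\label{lem:list}
For each sparse $x$ there is a set $P_x$ of vertices outside $S$, taken from distinct clouds of $x$, such that
\[ L_x=\{a\in\Sigma: f(a)\ne0\text{ for all }(x,f,t)\in P_x\} \]
has size at most $8q$. Moreover, $P_x$ uses only the parts $1,\dots,2k$ if $x\in A$, and only the parts $2k+1,\dots,4k$ if $x\in B$.
\end{lemma}
\begin{proof}
Call a cloud \emph{light} if $S$ contains at most half of it. At most $T/8=k/2$ clouds of $x$ are not light, so at least $k$ of the $2k$ permitted clouds are light. Start with $P_x=\emptyset$ and go through $k$ of these clouds, stopping as soon as $|L_x|\le8q$.

Suppose that $|L_x|>8q$ when we reach a cloud. For a random $f\in\Phi$, the number of zeros of $f$ in $L_x$ has mean $\mu=|L_x|/q>8$ and variance at most $\mu$. By Chebyshev's inequality, it is below $\mu/2$ with probability at most $4/\mu<1/2$. Since the cloud is light, it has a vertex outside $S$ whose map has at least $\mu/2$ zeros in $L_x$. We add this vertex to $P_x$, which multiplies $|L_x|$ by at most $1-1/(2q)$. If we do this $k$ times, then $|L_x|\le|\Sigma|e^{-k/(2q)}\le1$.
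\end{proof}

Let $xy$ be an edge with sparse end points. If no $a\in L_x$ has $\pi_{xy}(a)\in L_y$, then $P_x\cup P_y$ satisfies (i) and (ii). After padding it is an edge of $H$ disjoint from $S$, which is impossible. So such a label $a$ exists.

Now give each vertex with a non-empty list a uniformly random label from its list, and label the other vertices arbitrarily. Each edge with sparse end points is satisfied with probability at least $1/(64q^2)$. So some labeling satisfies at least a $1/(128q^2)>\gamma$ fraction of all the edges, and the formula is satisfiable. This completes the proof of Lemma \ref{lem:hyper}.

\section{Proof of Theorem \ref{theo:alg}}\label{sec:alg}
Round the slack of every client down to a power of $2$, leaving slack $0$ unchanged. Let $R_0<\dots<R_{L-1}$ be the distinct rounded values, so that $L\le\log_2D+2$. A client $v$ has \emph{class} $j(v)=j$ if its rounded slack is $R_j$. In that case $R_j\le\sigma(v)\le2R_j$. Let $h=\lceil\log_2L\rceil$. We give an algorithm with ratio $O((h+1)^2)$, which proves the theorem.

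\subsection{Cutting Tails}
We partition the classes hierarchically. For $0\le\ell\le h$, the \emph{boundaries} of level $\ell$ are the multiples of $2^\ell$. Define
\[ B^-(j)=\{2^\ell\lfloor j/2^\ell\rfloor:0\le\ell\le h\},\qquad B^+(i)=\{2^\ell\lceil i/2^\ell\rceil:0\le\ell\le h\}. \]
Each of these sets has at most $h+1$ elements.

\begin{lemma}\label{lem:boundary}
If $0\le i\le j<L$, then $B^+(i)\cap B^-(j)\ne\emptyset$.
\end{lemma}
\begin{proof}
Take the largest $\ell\le h$ such that $[i,j]$ contains a multiple $b$ of $2^\ell$. This multiple is unique. For $\ell=h$ this holds because $j<2^h$. For $\ell<h$ it holds because one of any two consecutive multiples of $2^\ell$ is a multiple of $2^{\ell+1}$. Hence $b=2^\ell\lceil i/2^\ell\rceil=2^\ell\lfloor j/2^\ell\rfloor$.
\end{proof}

\emph{Cutting $v$ at $b$}, for $b\in B^-(j(v))$, means shortening its window from $[c(r,v),D]$ to $[c(r,v),c(r,v)+R_b]$. The following definition describes routes whose clients are all cut at the same boundary.

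\begin{definition}
A \emph{$b$-route} is a route of regret at most $R_b$ on which every client $v$ has $b\in B^-(j(v))$. A \emph{canonical route} is a $b$-route for some $b$, labeled with that $b$.
\end{definition}

Canonical routes are feasible. Indeed, if $w$ is the last client of a $b$-route, then $b\le j(w)$, so the length of the route is at most $c(r,w)+R_b\le c(r,w)+\sigma(w)=D$.

\begin{lemma}[\bf Tail cutting]\label{lem:cut}
The clients can be covered by at most $K=4(h+1)\cdot\opt$ canonical routes.
\end{lemma}
\begin{proof}
Consider a route $P$ of an optimum solution, ending at $w$. Let $v$ be a client on $P$ of the smallest class, and call this class $i$. The part of $P$ after $v$ has length at most $\sigma(v)$, so $c(r,w)\ge c(r,v)-\sigma(v)$. Hence the regret of $P$ is at most $D-c(r,v)+\sigma(v)=2\sigma(v)\le4R_i$.

For each $b\in B^+(i)$ with $b<L$, let $P_b$ be obtained from $P$ by keeping only the clients $x$ with $b\in B^-(j(x))$. By Lemma \ref{lem:boundary}, these at most $h+1$ routes cover the clients of $P$. Since $b\ge i$, the regret of $P_b$ is at most $4R_b$.

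We split $P_b$ greedily, as in \cite{FS14}. Follow it until the next step would raise the regret of the current piece above $R_b$. At that point close the piece, and start a new one by going directly from the depot to the next client. Each closed piece, together with the step that follows it, accounts for more than $R_b$ of the regret of $P_b$. So at most three pieces are closed, and $P_b$ is replaced by at most four $b$-routes.
\end{proof}

\subsection{Algorithm}
We first cover the clients fractionally by canonical routes, using the standard exponential weights method \cite{PST95}. Let $Q=\lceil\log_2n\rceil+1$.

\begin{lemma}\label{lem:frac}
In polynomial time we can find a list of at most $12KQ$ canonical routes, with repetitions allowed, such that every client lies on at least $Q$ of them.
\end{lemma}
\begin{proof}
We build the list one route at a time. A client that lies on $a<Q$ routes so far has weight $2^{Q-1-a}$, and all other clients have weight $0$. The weights are integers of size at most $2n$.

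While the total weight $w_{\rm tot}$ is positive, we add a canonical route whose weight is at least a third of the maximum possible. To find one, we try every $b$ and every last client $w$ with $b\in B^-(j(w))$. For each choice we apply Theorem \ref{theo:orient} to the clients $v$ with $b\in B^-(j(v))$, using the end points $r$ and $w$ and the budget $c(r,w)+R_b$.

By Lemma \ref{lem:cut}, the route added has weight at least $w_{\rm tot}/(3K)$. Each of its clients loses at least half of its weight, so $w_{\rm tot}$ is multiplied by at most $1-1/(6K)$. Initially $w_{\rm tot}\le2^{2Q}$. After $12KQ$ steps it would be at most $2^{2Q}e^{-2Q}<1$, so the process has stopped by then.
\end{proof}

We now decide where to cut each client. The routes of the list that contain $v$ have labels in $B^-(j(v))$, so some label $b$ occurs on at least $Q/(h+1)$ of them. We cut $v$ at such a $b$. Let $U_b$ be the set of clients cut at $b$, and let $N_b$ be the number of routes in the list with label $b$.

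Restrict these $N_b$ routes to $U_b$ and give each of them the value $(h+1)/Q$. This is a fractional cover of $U_b$ by routes of regret at most $R_b$. For each non-empty $U_b$, Theorem \ref{theo:regret} gives $O((h+1)N_b/Q)$ routes on $U_b$ of regret at most $R_b$ that cover it. These are $b$-routes, so they are feasible. The algorithm returns all of them. Their number is
\[ O\Big(\frac{h+1}{Q}\sum_bN_b\Big)=O((h+1)K)=O((h+1)^2)\cdot\opt. \]
Since $h=O(\log\log D)$, Theorem \ref{theo:alg} follows.

\subsection{Extending to Relaxed Distance Bounds}
\begin{proof}[Proof of Corollary \ref{cor:bi}]
If $\eps D<1$, then $D<1/\eps$ and we apply Theorem \ref{theo:alg}. Otherwise we run the algorithm with the bound $D+\lfloor\eps D\rfloor$, which does not increase the optimum. All slacks now lie in $[\eps D/2,\,2D]$. So $L=O(\log\frac1\eps)$, and the ratio is $O((\log\log\frac1\eps)^2)$.

For the lower bound, apply Theorem \ref{theo:hard}(a) with $D=\lceil1/\eps\rceil-1$. Then $\eps D<1$. Since lengths are integers, every route of length at most $(1+\eps)D$ is feasible.
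\end{proof}

\end{document}
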